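# Peskin's synchronization conjectures for non-identical and infinite populations of pulse-coupled oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peskin conjectured in 1975 that leaky integrate-and-fire oscillators with excitatory all-to-all coupling synchronize, even when they are not quite identical. We prove this for any number $N$ of oscillators and almost every initial state, for heterogeneity up to the optimal order $1/N$. We then turn to the mean-field equation, whose theory has so far stopped at the first blow-up. We construct a unique global solution from every initial probability measure and derive it from the particle system. For leaky oscillators, an open dense set of initial densities collapses to a single Dirac mass in finite time. Near these densities, networks of any size with small heterogeneity $\delta$ synchronize up to a fraction $O(\delta)$, in a time independent of $N$. For strictly monotone phase response, every solution is asymptotically periodic.

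## 1. Model and results

Fix a threshold $L>1$ and a positive drift $F\in C^2[0,L]$. The oscillators are *leaky* if $F'<0$; Peskin's drift is affine and decreasing. Voltage is measured in units of the total pulse of the population, so $1/L$ is the coupling strength. Unless stated otherwise, $c$, $C$ and implied constants depend only on $F$ and $L$.

A **$\delta$-network** consists of $N$ oscillators with masses $m_j>0$, $\sum m_j=1$ (usually $m_j=1/N$). They have $C^1$ drifts $F_i$ and pulses $\varepsilon_{ij}$ with
$$|F_i-F|\le\delta,\qquad |\varepsilon_{ij}-m_j|\le\delta m_j .$$
Between firings, $\dot x_i=F_i(x_i)$. When $x_j$ reaches $L$, oscillator $j$ fires and adds $\varepsilon_{ij}$ to each $x_i$. Oscillators pushed to $L$ or beyond fire in turn at the same instant, each at most once. When this *avalanche* ends, all that fired are reset to $0$. The network *synchronizes* if, from some time on, every avalanche contains every oscillator.

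Define the phase $\phi(x)=\int_0^x dy/F(y)$, the free period $\Phi=\phi(L)$, and the phase response $K$ by $K(\phi(x))=1/F(x)$. The formal mean-field equation for the phase density $\rho$ and the firing rate $\nu(t)$ is
$$\partial_t\rho+\partial_\theta[(1+K\nu)\rho]=0,\qquad \nu=(1+K\nu)\rho\big|_{\theta=0}=(1+K\nu)\rho\big|_{\theta=\Phi}.\tag{1}$$
Every positive $C^2$ function $K$ arises in this way, and $K'$ has the sign of $-F'$. Our assumption $L=\int_0^\Phi d\theta/K>1$ is exactly the condition for (1) to have a stationary state [3, 4]. We call its rate $\nu_*$.

### Previous results

Peskin [1] conjectured that leaky oscillators synchronize (i) when they are identical and (ii) when they are nearly identical. Mirollo and Strogatz [2] proved (i) for fixed $N$ and almost every initial state.

For (ii), Senn and Urbanczik [5] treated non-leaky oscillators, and Bottani [6] gave mechanisms and simulations. Akhmet [7] records (ii) as unsolved and proves a perturbative result for non-additive pulses. The smallness required in that proof depends on the initial state. I know of no earlier almost-everywhere theorem for $N$ non-identical leaky oscillators.

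For (1), the best results are those of Mauroy and Sepulchre [4] and of Carrillo, Dou, Roux and Zhou [3]. Under additional conditions on $K''$, non-stationary classical solutions blow up if $K'>0$, and global classical solutions converge if $K'<0$. Blow-up means only that $\nu$ becomes infinite. These works do not continue the solution, show that the whole population synchronizes, or derive (1) rigorously; see also [8, §6.2].

Continuations exist for noisy models [9, 10, 12, 13]. The avalanche and reset rules used below were proposed for a noisy model in [11], without an existence theory.

### Solutions with avalanches

One definition covers finite and infinite populations.

**Definition.** A *$\delta$-system* is a measurable family, indexed by a probability space $(I,\pi)$, of right-continuous voltages $X_i:[0,\infty)\to[0,L)$ with left limits. Each has an initial value $X_i(0-)\in[0,L]$ and a locally finite set of firing times. The mean number $A(t)$ of firings in $[0,t]$ is finite, $A(0-)=0$, and the following hold.

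**(a)** There are drifts $F_i$ with $|F_i-F|\le\delta$ and inputs $B_i$ with $(1-\delta)\,dA\le dB_i\le(1+\delta)\,dA$. Oscillator $i$ fires at $t$ if and only if $X_i(t-)+\Delta B_i(t)\ge L$, and then $X_i(t)=0$. At other times $dX_i=F_i(X_i)\,dt+dB_i$.

**(b)** For $0<m\le\Delta A(t)$, we have $\pi\{i:X_i(t-)+(1+\delta)m\ge L\}\ge m$.

A *solution* is a $0$-system. We write $\mu_t$ for the law of $X_i(t)$. An *avalanche* is a jump of $A$, and it is *total* if $\Delta A=1$. An avalanche of a solution is *strict* if
$$\mu_{t-}((L-m,L])>m\qquad\text{for }0<m<\Delta A(t).$$

Condition (b) says that an avalanche is a chain reaction. It is a form of the physical jump condition of [9]. A classical solution of (1) gives a solution with $A'=\nu$, by following characteristics.

### Main results

**Theorem A (Peskin's second conjecture).** There is $c>0$ such that every $\delta$-network with $\delta\le c\min_j m_j$ and all $F_i'<0$ synchronizes in finite time from Lebesgue-almost every initial state.

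**Theorem B (continuation and mean-field limit).** No monotonicity of $F$ is assumed.

1. Every probability measure $\mu$ on $[0,L]$ is the initial law of a global solution, and $\mu$ determines $A$ and $(\mu_t)$ uniquely.
2. Take $\delta_n$-systems with $\delta_n\to0$ whose initial laws converge weakly to $\mu$. Suppose that $\Delta A(v)=0$ and that all avalanches of the solution in $[0,v]$ are strict. Then $A_n(v)\to A(v)$ and $\mu^n_v\to\mu_v$ weakly. For each avalanche time $u<v$ there are $u_n\to u$ with $\Delta A_n(u_n)\to\Delta A(u)$.

**Theorem C (generic synchronization, uniformly in $N$).** Let $F'<0$. There is a weakly open set $\mathcal U$ of probability measures on $[0,L]$ with the following properties.

1. The densities in $\mathcal U$ are $L^1$-dense among all probability densities.
2. For each $\mu\in\mathcal U$ there are $\delta_\mu>0$ and $t_\mu<\infty$ such that the following holds. Every $\delta$-system with $\delta\le\delta_\mu$ and initial law within $W_1$-distance $\delta_\mu$ of $\mu$ has avalanches at times $u_0<u_1<\cdots$, with $u_0\le t_\mu$ and
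$$\Delta A(u_k)\ge1-C\delta,\qquad |u_{k+1}-u_k-\Phi|\le C\delta\qquad(k\ge0).$$

Taking $\delta=0$ shows that **for an open dense set of initial densities, the mean-field solution becomes a single Dirac mass in finite time**.

If $N$ initial voltages are drawn independently from $\mu\in\mathcal U$, conclusion 2 holds with probability at least $1-2e^{-2N\delta_\mu^2/L^2}$, by the Dvoretzky–Kiefer–Wolfowitz inequality. Neither $\delta_\mu$ nor $t_\mu$ depends on $N$.

The last theorem covers every initial law. Let
$$T(s)=\inf\{t\ge0:A(t)\ge s\},\qquad s>0,$$
so that $T(n+\cdot)$ on $(0,1)$ is the pattern of firing times in round $n$.

**Theorem D (asymptotic periodicity).** Suppose $F'$ does not vanish on $[0,L]$. For every solution there are constants $c_n$ such that $c_{n+1}-c_n$ has a positive limit and $T(n+\cdot)-c_n$ converges in $L^1(0,1)$. If the solution has no avalanches, then:

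- when $F'<0$, it is the stationary solution;
- when $F'>0$, $T(s)-s/\nu_*$ converges exponentially to a constant.

In particular, if $K'>0$, every non-stationary classical solution of (1) blows up, with no condition on $K''$.

**Sharpness.** Give a group of mass $m$ the drift $F+\delta$, and the rest the drift $F$. After a total avalanche, the fast group reaches $L$ while the rest is below $L-c\delta$. If $m<c\delta$ and $\delta$ is small, the fast group fires alone and the rest then fires without it. Taking $m=1/N$ and $m=c\delta/2$ shows that the orders $1/N$ in Theorem A and $\delta$ in Theorem C are optimal.

Strictness is needed in Theorem B. Two atoms of mass $\frac12$ at $L$ and $L-\frac12$ merge at once. If the second is lowered slightly, they fire separately and end up about $\frac12$ apart.

The stationary state shows that Theorem C cannot hold for all densities. Its genericity is topological, and we do not estimate $\delta_\mu$ or $t_\mu$.

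**Method.** We use quantiles and the spike count as a clock, as in [3]; this clock originates in [12, 13]. In [3], $1/\nu$ appears as a Lagrange multiplier. We show that its primitive $T$ is a running maximum, as in Skorokhod's reflection formula, and that the flat pieces of $T$ are the avalanches. For Theorem C we find a convexity condition that the dynamics preserves and that forces a continuum to condense into finitely many atoms. We then perturb the atoms and solve backward in time.

## 2. Preliminaries

Extend $F$ to $\mathbb R$ with $F,1/F,F',F''$ bounded, keeping the strict sign of $F'$ if it has one. Then $K,1/K,K',K''$ are bounded. Throughout, $\delta$ is below a small constant, and $h>0$ is fixed so that for all such $\delta$
$$(\sup F+\delta)h+1+\delta<L.\tag{2}$$

In a $\delta$-network, (2) rules out a first repeated firing in any time interval of length $h$. So the dynamics is globally defined. It satisfies (a), where $B_i$ is the sum of the pulses sent to $i$, including a harmless self-pulse. For (b), list the members of an avalanche in firing order. Those whose predecessors have total mass less than $m$ have mass at least $m$, and they lie in the set in (b). Thus $\delta$-networks are $\delta$-systems.

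**Lemma 1.** In a $\delta$-system, no oscillator fires twice in $[u,u+h]$. Hence $A(u+h)-A(u-)\le1$.

*Proof.* Take $u=0$, and choose $\eta>0$ with $(\sup F+\delta)h+(1+\delta)(1+\eta)<L$. If $v\le h$ and $A(v)\le1+\eta$, nobody fires twice in $[0,v]$, so $A(v)\le1$.

Thus, if the lemma fails, there is $v\le h$ with $A(v-)\le1$ and $A(v)\ge1+\eta$. Apply (b) with $m=1+\eta-A(v-)$. By the choice of $\eta$, the set in (b) contains no oscillator that fired before $v$. Its mass is therefore at most $1-A(v-)<m$, a contradiction. ∎

Let $P_T(\alpha,\beta;\theta)$ be the value at $r=\beta$ of the solution of
$$\xi'(r)=K(\xi(r)+T(r)),\qquad \xi(\alpha)=\theta .$$
We allow $\beta<\alpha$. With $E=\exp\int_\alpha^\beta K'(\xi+T)\,dr$, we have
$$\partial_\theta P_T=E,\qquad \partial_\beta P_T=K(P_T+T(\beta)),\qquad \partial_\alpha P_T=-E\,K(\theta+T(\alpha)),\tag{3}$$
the last two at continuity points of $T$. For bounded $|\beta-\alpha|$, the map $P_T$ is Lipschitz in its three arguments, and $|P_T-P_{\tilde T}|\le C\,|\int_\alpha^\beta|T-\tilde T||$.

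**Lemma 2.** Start oscillator $i$ either from $(u,\alpha,\theta)=(0,0,\phi(X_i(0-)))$ or from $(u,A(u),\phi(X_i(u)))$. If it does not fire after this start and before time $v$, then for $A(v-)\le s\le A(v)$,
$$\phi\big(X_i(v-)+s-A(v-)\big)=v+P_T(\alpha,s;\theta-u)+O(\delta).$$

*Proof.* Parametrize the graph $\{(t,s)\}$ of $A$, with its jumps filled in, by $t+s$. Both coordinates are Lipschitz, and $t=T(s)$ holds $ds$-almost everywhere.

Fill in the jumps of the voltage linearly. It becomes a Lipschitz function $x$ with $x'=F(x)t'+s'+O(\delta)$. Hence $\xi=\phi(x)-t$ satisfies $\xi'=K(\xi+T(s))s'+O(\delta)$. The parameter interval has bounded length, since $x'\ge c$ and $x\le L+2$. Gronwall's inequality finishes the proof. ∎

For $\delta=0$ the formula is exact, and it holds for oscillators driven by any prescribed $A$.

## 3. Finite networks: proof of Theorem A

**Step 1: no overtaking.** We claim that if $j$ fires at consecutive times $u<u'$, then every $i$ fires in $(u,u']$.

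Suppose $i$ does not. At time $u$ we have $x_i\ge0=x_j$. Until $j$ reaches threshold, the two receive pulses from the same oscillators. The elapsed time and the total mass of these pulses are bounded by $C$, since $x_i$ stays below $L$. By Gronwall's inequality, $x_i\ge L-C\delta$ when $j$ fires. The pulse of $j$ is at least $m_j/2$, which exceeds $C\delta$ if $c$ is small. So $i$ fires, a contradiction.

Consequently, oscillators that fire together always do so afterwards (compare [7]). Once everyone has fired, group the oscillators by their last firing time. Groups can only merge, so eventually there are $k$ fixed groups $C_l$, $l\in\mathbb Z/k$. By the claim they fire in cyclic order. We must show that $k\ge2$ occurs only on a null set.

**Step 2: volume expansion.** We adapt the argument of [2]. Extend each $F_i$ to a $C^1$ function on $\mathbb R$ with $F_i$ and $1/F_i$ positive and bounded. Let $\phi_i$ be the corresponding phase. The pulse of $C_l$ acts on this phase by the increasing diffeomorphism
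$$\Psi_{i,l}(\theta)=\phi_i\big(\phi_i^{-1}(\theta)+\varepsilon\big),\qquad \varepsilon=\sum_{j\in C_l}\varepsilon_{ij}.$$
Its derivative is $F_i(x)/F_i(x+\varepsilon)$, where $x=\phi_i^{-1}(\theta)$. When $0\le x\le x+\varepsilon\le L$, this is at least some $\lambda>1$ depending on the network.

Let $g=(g_1,\dots,g_{k-1})$ be the time gaps between successive firings of $C_l,\dots,C_{l+k-1}$. After the last of these, the time that $i\in C_l$ needs to reach threshold is
$$\gamma_i(g)=\phi_i(L)-\Psi_{i,l+k-1}\big(g_{k-1}+\cdots\Psi_{i,l+2}(g_2+\Psi_{i,l+1}(g_1))\cdots\big).$$
So the next gap vector is
$$R_l(g)=\big(g_2,\dots,g_{k-1},\min_{i\in C_l}\gamma_i(g)\big).$$
Each $\gamma_i$ is strictly decreasing in $g_1$, so $R_l$ is injective. On the compact set $\Omega_l=\{g\ge0:\min_{i\in C_l}\gamma_i(g)\ge0\}$, each smooth branch of $R_l$ has Jacobian $|\partial\gamma_i/\partial g_1|\ge\lambda$.

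Let $\Sigma_l\subset\Omega_l$ be the compact set of $g$ whose successive images lie in $\Omega_{l+1},\Omega_{l+2},\dots$. Then $R_l\Sigma_l\subset\Sigma_{l+1}$, so $|\Sigma_{l+1}|\ge\lambda|\Sigma_l|$. Going around the cycle gives $|\Sigma_l|=0$.

**Step 3: pulling back to time zero.** Each avalanche has a *leader*, which reaches $L$ by its own drift. Fix the members and a leader of each of the first $n$ avalanches, where the last $k$ are the final groups. There are countably many such choices.

By formulas like those of Step 2, the avalanche times satisfy
$$t_r=\Gamma_r(y_r,t_{p+1},\dots,t_{r-1}),\qquad 1\le r\le n .$$
Here $y_r=t_p$ is the leader's previous firing time or, if there is none, $y_r$ is its initial voltage and $p=0$. Each $\Gamma_r$ is globally defined and $C^1$, and $\partial\Gamma_r/\partial y_r\neq0$.

These equations define a $C^1$ map from initial states to $(t_{n-k+1},\dots,t_n)$. We show that it is a submersion. By Step 1, the $y_r$ are distinct variables, and none is among the last $k$ times. Prescribe variations of those $k$ times. Then go through the other times from latest to earliest, and finally through the initial voltages. If the variable is some $y_r$, solve the linearized $r$-th equation for its variation. Otherwise set its variation to zero. This solves all the linearized equations.

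Preimages of null sets under $C^1$ submersions are null. Together with Step 2, this proves Theorem A. ∎

## 4. Proof of Theorem B

Let $\theta_i$ be the initial phases. Let $q:(0,1]\to[0,\Phi]$ be their nonincreasing, left-continuous quantile function, so that $q(s)\ge\theta$ if and only if $\pi\{\theta_i\ge\theta\}\ge s$. For bounded $f$ on $(0,1]$, put
$$G_{f,q}(s)=\Phi-P_f(0,s;q(s)),\qquad \Lambda_qf(s)=h\wedge\sup_{0<r\le s}G_{f,q}(r)^+ .$$
Then
$$|\Lambda_qf-\Lambda_q\tilde f|(s)\le C\int_0^s|f-\tilde f|.\tag{4}$$
By Picard iteration, $\Lambda_q$ has a unique fixed point. It is nondecreasing and left-continuous.

**Lemma 3.** For a $\delta$-system, let $\hat T=T\wedge h$ and $G=G_{\hat T,q}$. Then
$$v\le G(A(v)+)+C\delta\qquad\text{whenever }v\le h\text{ and }A(v)<1,\tag{5}$$
and $|\hat T-\Lambda_q\hat T|\le C\delta$ on $(0,1]$.

*Proof.* Note that $\hat T=T$ on $(0,A(h)]$. If $A(v)<s\le1$, some oscillator with $\theta_i\ge q(s)$ has not fired by time $v$. Lemma 2 gives $v+P_T(0,A(v);q(s))\le\Phi+C\delta$. Letting $s\downarrow A(v)$ proves (5). Applying (5) to all $v<\hat T(s)$ gives $\hat T\le\Lambda_q\hat T+C\delta$.

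For the reverse inequality it suffices to show $G(s)\le T(s)+C\delta$ for $s\le A(h)$. Put $v=T(s)$ and $m=s-A(v-)$. The oscillators that fired before $v$ have mass $A(v-)$. By (2), they are disjoint from the set in (b), which has mass at least $m$. By Lemma 2, all oscillators in both sets satisfy $v+P_T(0,s;\theta_i)\ge\Phi-C\delta$. Their total mass is at least $s$, so the same inequality holds with $q(s)$ in place of $\theta_i$. ∎

**Uniqueness.** For $\delta=0$, the function $\hat T$ is the fixed point of $\Lambda_q$. This determines $A$ on $[0,h)$. Then $A$ determines each trajectory from its initial value. Repeat from $\mu_{h-}$.

**Existence.** Let $f=\Lambda_qf$ and $G=G_{f,q}$. For $v<h$, put $A(v)=|\{s:f(s)\le v\}|$. Drive oscillators $s\in(0,1]$, with initial phases $q(s)$, by this $A$. By (2), none fires twice. Oscillator $s$ has fired by time $v$ exactly when
$$v+P_f(0,A(v);q(s))\ge\Phi .$$
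If $s\le A(v)$, this holds because $G(s)\le f(s)\le v$. If $s>A(v)$, then $G(r)>v$ for some $r\in(A(v),s]$. It then fails, because $P_f(0,A(v);q(s))\le P_f(0,r;q(r))$. Thus $A$ is the mean spike count.

For $s=A(v-)+m\le A(v)$, the inequality $G(s)\le v$ gives $X_r(v-)+m\ge L$ for all $r\in(A(v-),s]$. This is (b). These properties depend only on the initial law, so the construction can be repeated from time $h$.

**Convergence.** By restarting at continuity points of $A$, we may assume $v<h$. At continuity points of $q$ in $(0,1)$ we have $q_n\to q$. Also, each function $r\mapsto G_{f,q}(r)+r\sup K$ is nondecreasing. Hence, with $G=G_{\hat T,q}$,
$$\limsup_n G_{f_n,q_n}(r_n+)\le G(r+)\quad\text{if }f_n\to\hat T\text{ in }L^1\text{ and }r_n\to r<1 .\tag{6}$$
From (6) and the left-continuity of $G$ we get $\Lambda_{q_n}\hat T\to\Lambda_q\hat T$ almost everywhere. Lemma 3, (4) and Gronwall's inequality now give $\hat T_n\to\hat T$ in $L^1$. By monotonicity the convergence holds almost everywhere, and $A_n\to A$ at continuity points in $[0,h)$.

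Next we show that avalanches do not split. Put $e(s)=A(T(s))$ and $e_n(s)=A_n(T_n(s))$. For almost every $s<A(v)$, all limit points of $e_n(s)$ lie in $[s,e(s)]$. Suppose one of them is $r<e(s)$. Outside a countable set of $s$, the point $r$ is then interior to $(A(u-),A(u))$, where $u=T(s)$.

Applying (5) at time $T_n(s)$, and then (6), gives $u\le G(r+)$. On the other hand, strictness says that $X_{r'}(u-)+r-A(u-)>L$ for $r'$ slightly above $r$. By Lemma 2 this means $G(r+)<u$, a contradiction. So $e_n\to e$ almost everywhere. Since $T_n$ is constant on $[s,e_n(s)]$, letting $s\downarrow A(u-)$ proves the assertion about avalanches.

It remains to compare the laws at time $v$. The phases of the oscillators that have fired are distributed, up to $O(\delta_n)$, as
$$v+P_{T_n}(e_n(s),A_n(v);-T_n(s)),\qquad s\in(0,A_n(v)].$$
This converges almost everywhere to the corresponding expression for the solution.

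The other oscillators have phase $\zeta_i+O(\delta_n)$, where $\zeta_i=v+P_{T_n}(0,A_n(v);\theta_i)$. They include all those with $\zeta_i<\Phi-C\delta_n$. So every weak limit of their distribution dominates the limit law of $\zeta$ restricted to $\{\zeta<\Phi\}$. The latter is the unfired part of the solution. Both have mass $1-A(v)$, so they are equal. ∎

## 5. A giant avalanche persists

**Proposition 4.** There is $\epsilon_0>0$ with the following property. Suppose $\delta\le\epsilon_0$ and a $\delta$-system has $\Delta A(u_0)\ge1-\epsilon_0$. Then there are times $u_0<u_1<\cdots$ with $u_{k+1}-u_k\le C$ such that, for $k\ge R:=\lceil2L\rceil$,
$$\Delta A(u_k)\ge1-C\delta,\qquad |u_{k+1}-u_k-\Phi|\le C\delta .$$

*Proof.* Let $S_k$ be the set that fires at $u_k$. Suppose inductively that $\eta_k=1-\pi(S_k)$ is below a small constant.

Let $y$ solve $dy=F(y)\,dt+dA$ with $y(u_k)=0$ and no reset. This flow preserves order. By Lemma 2 there is $C_1$ such that, while $y\le L+2$:

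- an oscillator that has not fired after $u_k$ has voltage at least $y-C_1\delta$;
- an oscillator that has fired at or after $u_k$ has voltage at most $y+C_1\delta$.

Both bounds also apply to the value before reset at the next firing.

Let $u_{k+1}$ be the first time at which $y\ge L+C_1\delta$. Every oscillator fires in $(u_k,u_{k+1}]$. Call a spike in $[u_k,u_{k+1})$ a *repeat* if its oscillator has already fired in that interval. Let $D_k$ be the set of oscillators with a repeat. Then
$$S_k\setminus D_k\subset S_{k+1}.\tag{7}$$

*Repeats have total mass $O(\delta)$.* None occurs before the first time $\sigma$ at which $y\ge L-C_1\delta$, so assume $\sigma<u_{k+1}$. All spikes in $(\sigma,u_{k+1})$ together have mass at most $2C_1\delta$, since they raise $y$.

At $\sigma$, write $\Delta=\Delta A(\sigma)\le1$. An oscillator repeating at $\sigma$ has $X_i(\sigma-)<L-\Delta+2C_1\delta$. If $m=\Delta-(2C_1+2)\delta$ is positive, the set in (b) for this $m$ contains no such oscillator, and all its members fire at $\sigma$. So the repeats at $\sigma$ have mass at most $(2C_1+2)\delta$. This bound is trivial if $m\le0$.

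*The period.* It follows that $\eta_{k+1}\le\eta_k+C\delta$, and that the spikes in $(u_k,u_{k+1})$ have mass at most $\eta_k+C\delta$. Apply (b) at $u_{k+1}$ with $m$ slightly above $\eta_k$. The set in (b) meets $S_k$, so $y(u_{k+1}-)=L+O(\eta_k+\delta)$. Hence
$$u_{k+1}-u_k=\Phi+O(\eta_k+\delta).\tag{8}$$

*Stragglers are reabsorbed.* An oscillator $i\notin S_k\cup S_{k+1}\cup D_k$ fires exactly once in $(u_k,u_{k+1})$ and receives input $O(\eta_k+\delta)$ there. By (8),
$$X_i(u_{k+1}-)=X_i(u_k)+O(\eta_k+\delta).$$
It then receives the pulse of $S_{k+1}$ without firing, so $X_i(u_{k+1})\ge X_i(u_k)+\frac12$. This cannot happen $R$ times in a row.

With (7), this shows that for $k\ge R$ the complement of $S_k$ lies in $D_{k-1}\cup\dots\cup D_{k-R}$. Thus $\eta_k\le\epsilon_0+kC\delta$ for $k\le R$, and $\eta_k\le RC\delta$ for $k\ge R$. For small $\epsilon_0$ this closes the induction. ∎

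## 6. An equation for the firing times

In this section $\delta=0$. Index the oscillators by $s\in(0,1]$, with initial phases $q(s)$. Give the $(n+1)$-th spike of oscillator $s$ the *label* $s+n$.

All oscillators receive the same input, the flow preserves order, and an oscillator just reset is behind all the others. So the spike time is nondecreasing in the label. Its distribution function is $A$, so it equals $T$ outside a countable set. We ignore countable sets of labels, and values at endpoints of intervals are one-sided limits.

For $s>0$, put $a(s)=A(T(s)-)$ and $e(s)=A(T(s))$. We identify an avalanche with its interval of labels $(a,e]$. For $-1<s\le0$, put $T(s)=-q(s+1)$ and $e(s)=0$.

Let $Y(s)$ be the voltage just before spike $s$. It is nonincreasing on each avalanche and equals $L$ off avalanches. Define the *overshoot*
$$\omega(s)=Y(s)+s-a(s)-L .$$
Condition (b) says that $\omega\ge0$. An avalanche is strict exactly when $\omega(s+)>0$ throughout its interior. By Lemma 2, for $s>-1$,
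$$T(s+1)+P_T(e(s),s+1;-T(s))=\phi(L+\omega(s+1)),\qquad 0\le\omega(r)\le r-a(r).\tag{9}$$

Conversely, suppose a nondecreasing $T$ with $T(0)<0<T(0+)$ satisfies (9), and drive the oscillators by its inverse $A$. By Lemma 2 and the bounds on $\omega$, the oscillator due to fire spike $s$ has voltage at most $L$ just before $T(s)$. It has voltage at least $L$ after receiving the pulses up to label $s$. So it fires exactly at $T(s)$, and (b) holds. Thus $T$ defines a solution.

Put $G(s+1)=\Phi-P_T(e(s),s+1;-T(s))$. Then $T-G=\phi(L+\omega)-\Phi$ is nonnegative, vanishes off avalanches, and tends to zero at the left end of each avalanche. Therefore
$$T(s)=\sup_{0<r\le s}G(r).\tag{10}$$

## 7. Proof of Theorem C

Let $F'<0$, so that $K'>0$. Define $\mathcal U$ as the set of $\mu$ for which there are $\delta_\mu\in(0,\epsilon_0]$ and $t<\infty$ with this property: every $\delta_\mu$-system with initial law within distance $\delta_\mu$ of $\mu$ has an avalanche of mass at least $1-\epsilon_0$ before time $t$.

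This set is weakly open, and Proposition 4 gives part 2 of the theorem. By Theorem B,

$(\ast)$ *$\mathcal U$ contains every $\mu$ whose solution has a total avalanche and only strict avalanches.*

We will approximate any density in total variation by such measures.

### 7.1 Condensation into finitely many atoms

A *block* is a maximal interval $J=(\alpha,\beta]\subset(-1,\infty)$ on which $T$ is continuous. Call a solution *regular* if it satisfies the following.

- **(R1)** $T(0)<0<T(0+)$, and the jumps of $T$ are locally finite. On each block, $T$ is Lipschitz, is constant on a nonempty *head* $(\alpha,p]$, and has derivative bounded away from zero on the *tail* $(p,\beta]$. Only finitely many tails are nonempty.
- **(R2)** For each block $J$, the translate $J+1$ lies in a block.
- **(R3)** $\omega>0$ at each point that is interior both to an avalanche and to some $J+1$.

A regular solution consists of finitely many atoms after a finite time.

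Call an initial law a *comb* if $(-1,0]$ splits into finitely many blocks, with $T(-1+)>-\Phi$ and $T(0)<0$, and on each block:

- $T$ is constant on a nonempty head;
- $T$ is $C^2$ on the closed tail, with $T'>0$ and $T''\ge W_0$.

The constant $W_0$ depends only on $F$ and $L$, and is chosen in the next proof.

**Lemma 5.** The solution starting from a comb is regular.

*Proof.* Call the blocks in $(-1,0]$ and their positive integer translates *cells*. Put
$$\lambda=\exp\min_{[0,\phi(L+1)]}K'>1,\qquad Z=\frac{K(\Phi)}{\lambda-1}.$$
For a constant $W>0$ chosen below, call a Lipschitz function $f$ *steep* if $f'\ge W$ almost everywhere on $\{f\le Z\}$. If a steep $f$ is positive at $r$, then $f\ge\min(f(r),Z)$ to the right of $r$.

*Step 1: the structure of cells is preserved.* We show by induction that on each cell in $(0,\infty)$:

- $T$ is continuous;
- $T$ is constant on a head that contains the translate of the previous head;
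- on the remaining tail, if any, $T'$ is steep and bounded away from zero.

Let $(\alpha,\beta]$ be a cell with head $(\alpha,p]$, and consider its translate. The oscillators of the head fire together again. So on $(\alpha+1,p+1]$, $T$ is constant and $\omega$ has slope $1$. In particular $\omega(p+1)>0$. If $p=\beta$ we are done.

Otherwise $G$ is continuous on the new cell, and so is $T$, by (10). For $s\in(p,\beta)$, formula (3) gives
$$G'(s+1)=f(s)-\big[K(\phi(L+\omega(s+1)))-K(\Phi)\big],\tag{11}$$
where
$$f(s)=E(s)\big(T'(s)+K(0)\mathbf 1_{s>0}\big)-K(\Phi),$$
$$E(s)=\exp\int_{e(s)}^{s+1}K'\big(T(r)+P_T(e(s),r;-T(s))\big)\,dr .$$
The argument of $K'$ lies in $[0,\phi(L+1)]$. So $E\ge1$, and $E\ge\lambda$ when $s>0$. By (3), $E$ is Lipschitz with $|E'|\le C(1+T')$. Hence
$$f'\ge ET''-C_2(1+T')^2,$$
where $C_2$ depends only on $F$ and $L$. Choose
$$W=\frac{C_2(1+Z)^2}{\lambda-1},\qquad W_0=W+C_2(1+Z+K(\Phi))^2 .$$
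If $s>0$ and $f\le Z$, then $T'\le Z$, so almost everywhere $f'\ge\lambda W-C_2(1+Z)^2=W$. If $s<0$ and $f\le Z$, then $T'\le Z+K(\Phi)$, and again $f'\ge W$. Thus $f$ is steep.

Let $p'$ be the first point of $(p,\beta)$ with $\omega(p'+1)=0$. If there is none, (10) shows that the new cell is all head. Otherwise $T$ is constant up to $p'+1$, and $G(p'+1)>G(p+1)$. The bracket in (11) is nonnegative, so $f$ is positive somewhere in $(p,p')$. By steepness, $f$ is bounded away from zero on $[p',\beta]$.

By (11), $G'>0$ near every zero of $\omega$ in $[p'+1,\beta+1]$. By (10), $\omega$ then stays zero to the right of each such point. So $T=G$ and $T'(s+1)=f(s)$ on this whole interval. This completes the induction.

*Step 2: tails disappear.* Suppose a cell with right end $\beta$ and its translate both have nonempty tails. Write $g(\beta)=T(\beta+)-T(\beta)$. Since $\partial_\theta P_T\ge1$,
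$$g(\beta+1)\ge G((\beta+1)+)-G(\beta+1)\ge g(\beta)+(\inf K)\big(e(\beta+)-e(\beta)\big).$$
For $\beta\le0$ we have $g(\beta)>0$; at $\beta=0$ this uses $T(0+)=\Phi+T(-1+)>0$. So every nonempty tail is followed by a jump.

For $\beta\ge0$, the difference $e(\beta+)-e(\beta)$ is at least the length of the shortest initial head. Thus the jump grows by a fixed amount in each round in which the tail survives. But $g(\beta)\le\Phi$ for $\beta>0$, because every oscillator fires in each time interval of length $\Phi$. So only finitely many tails are nonempty.

Each block is therefore a finite union of cells, of which only the last can have a tail. This gives (R1). Property (R2) holds because heads stay together and $T$ has no jump inside a cell. Property (R3) holds because $\omega$ has slope $1$ on translated heads and is positive on $[p+1,p'+1)$. ∎

### 7.2 Perturbing backward in time

Take a regular solution and a time $v$ that is not an avalanche time. Put $S=A(v)$, and take $v$ so late that $S>1$ and $(S-1,\infty)$ contains no tails. By (R2), $(S-1,S]$ is a union of blocks, say $k$ of them. They correspond to the $k$ atoms of $\mu_v$.

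**Lemma 6.** Let $\chi\ge0$ be a function on $(0,S]$ that is Lipschitz on each translated block and constant on each translated head. Suppose that $\tilde\omega=\omega+\epsilon\chi$ satisfies $\tilde\omega(s)\le s-a(s)$ for small $\epsilon>0$. On the $k$ blocks in $(S-1,S]$, prescribe constant values $\tilde T$ within $\epsilon$ of $T$.

Then for small $\epsilon$ there is a regular solution $\tilde T$ with these values, with overshoot $\tilde\omega$ on $(0,S]$, and with the same blocks and heads in $(-1,S]$. On these blocks,
$$\|\tilde T-T\|_\infty+\|\tilde T'-T'\|_\infty=O(\epsilon).$$
The constant depends on the solution, on $v$ and on $\chi$.

*Proof.* Keep $a$ and $e$ fixed, and write (9) in backward form:
$$\tilde T(s)=-P_{\tilde T}\big(s+1,e(s);\ \phi(L+\tilde\omega(s+1))-\tilde T(s+1)\big),\qquad -1<s\le S-1.\tag{12}$$
We solve this block by block, from right to left. For a block $J$, the translate $J+1$ lies in a block already treated. By (9), $\omega$ is Lipschitz on $J+1$. So (12) is a Volterra equation on $J$. Picard iteration and Gronwall's inequality give a unique bounded solution. It is Lipschitz and lies within $O(\epsilon)$ of $T$.

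On the head of $J$, the quantities $e(s)$, $\tilde T(s+1)$ and $\tilde\omega(s+1)-s$ are constant. Where $\tilde T$ is constant, the flow $P_{\tilde T}$ is translation at unit speed in voltage. So the right side of (12) is constant on the head.

On the tail, differentiating (9) gives
$$E(s)\big(T'(s)+K(0)\mathbf 1_{s>0}\big)=T'(s+1)+K\big(\phi(L+\omega(s+1))\big)\big(1-\omega'(s+1)\big).$$
The same identity holds for the perturbed quantities. Hence $\tilde T'-T'=O(\epsilon)$.

For small $\epsilon$, the finitely many jumps and the slopes on the tails stay positive, and $\tilde T(0)<0<\tilde T(0+)$. So $\tilde T$ is nondecreasing and has the same $a$ and $e$. The $k$ phases at time $v$ stay in $(0,\Phi)$.

By the converse statement in Section 6, $\tilde T$ defines a solution up to time $v$. It continues as a $0$-network of $k$ oscillators. Properties (R1) and (R2) follow. Property (R3) holds up to $S$ because $\tilde\omega\ge\omega$. Beyond $S$ it holds because the overshoot has slope $1$ on translated heads. ∎

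The perturbed initial law has the same atomic mass as the original one. Its absolutely continuous part converges in $L^1$ to the original one as $\epsilon\to0$. Indeed, on each initial tail $\tilde T=\psi\circ T$, where $\psi$ extends to a bi-Lipschitz map of $\mathbb R$ with $\psi\to\mathrm{id}$ and $\psi'\to1$ uniformly. Push-forward by such maps is an $L^1$ isometry and converges to the identity on $C_c(\mathbb R)$, hence on $L^1$.

### 7.3 Density

*Approximation by a comb.* It suffices to approximate a step density of phases whose support is an interval inside $(0,\Phi)$. Such a density corresponds to a piecewise linear increasing function $T_0$ on $(-1,0]$.

Fix $\eta\in(0,1)$, and divide the linear pieces into short intervals $(\alpha,\alpha+\ell]$. On such an interval, where $T_0$ has slope $z$, put
$$T(s)=T_0(\alpha)+zr+\tfrac12W_0r^2,\qquad r=(s-\alpha-\eta\ell)^+ .$$
For small $\ell$ we have $T(\alpha+\ell)<T_0(\alpha+\ell)$, so this is a comb. Its atoms have total mass $\eta$. Its absolutely continuous part lies below the step density and has mass $1-\eta$. By Lemma 5 its solution is regular.

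*Forcing synchronization.* Apply Lemma 6 with $\chi=0$. Let $e_1<\dots<e_k=S$ be the right ends of the last $k$ blocks, and let $\tilde T_j$ be the prescribed values. The phases of the atoms at time $v$ are
$$v+P_{\tilde T}(e_j,S;-\tilde T_j),\qquad 1\le j\le k .$$
The $j$-th phase depends only on $\tilde T_j,\dots,\tilde T_k$, and its derivative in $\tilde T_j$ is nonzero. So these phase vectors fill an open set. By Theorem A with $\delta=0$, some of them synchronize. Thus an arbitrarily small perturbation gives a regular solution with a total avalanche.

*Making the avalanches strict.* Apply Lemma 6 to this new solution, with $v$ after synchronization and $\tilde T=T$ on $(S-1,S]$.

Strictness fails only at points $\sigma$ interior to an avalanche with $\omega(\sigma+)=0$. By (R3), each has the form $\sigma=\alpha+1$ for a block $(\alpha,\beta]$, with head $(\alpha,p]$. For each such block put
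$$\chi=1\ \text{ on }(\alpha+1,p+1],\qquad \chi=\frac{\omega}{\omega(p+1)}\ \text{ on }(p+1,\beta+1].$$
Put $\chi=0$ elsewhere. Where $\chi(s)>0$, the label $s$ lies to the right of the corresponding $\sigma$, in the same avalanche. There,
$$s-a(s)-\omega(s)=L-Y(s)\ge L-Y(\sigma+)=\sigma-a(\sigma)>0 .$$
So Lemma 6 applies. The resulting solution has a total avalanche, and all its avalanches are strict. By $(\ast)$, its initial law lies in $\mathcal U$.

Finally, spread each initial atom over a very short interval. Since $\mathcal U$ is weakly open, this gives a density in $\mathcal U$. If both perturbations were small enough, it lies within $3\eta$ of the step density in $L^1$. This proves Theorem C. ∎

## 8. Proof of Theorem D

If some avalanche has mass at least $1-\epsilon_0$, Proposition 4 shows that the solution is eventually a single periodic atom. So assume that all avalanches are smaller. We derive an averaging identity, which extends the one for $1/\nu$ in [3, §5.1], and apply Doeblin's contraction argument.

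**An identity with summable errors.** Oscillators that fire together stay together. Hence
$$\kappa(s)=\Delta A(T(s+1))-\Delta A(T(s))$$
is nonnegative, and $\int_0^\infty\kappa\le1$ by telescoping. Both $a(s)+1-a(s+1)$ and $e(s+1)-1-e(s)$ lie in $[0,\kappa(s)]$.

The function $Y(\cdot+1)$ is constant on the avalanche of $s$, and $\omega\ge0$. So $L-\kappa(s)\le Y(s+1)\le L$. By Lemma 2,
$$T(s+1)+P_T(e(s),a(s)+1;-T(s))=\Phi+O(\kappa(s)).\tag{13}$$
The shifted function $T(\cdot+1)$ satisfies the same equation, with the same limits $e(s)$ and $a(s)+1$, up to an error $O(\kappa(s)+\kappa(s+1))$.

Subtract the two equations and put $D=T(\cdot+1)-T$, so that $h\le D\le\Phi$. The difference $z$ of the two flows solves $z'=k(r)(z+D(r))$ with $z(e(s))=-D(s)$. Here $k$ is a difference quotient of $K$ on a fixed compact set. It has the sign of $K'$, and $c\le|k|\le C$. Solving for $z$ gives
$$D(s+1)-E(s)D(s)+\int_{e(s)}^{a(s)+1}w(s,r)D(r)\,dr=O(\kappa(s)+\kappa(s+1)),\tag{14}$$
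where now
$$E(s)=\exp\int_{e(s)}^{a(s)+1}k,\qquad w(s,r)=k(r)\exp\int_r^{a(s)+1}k,\qquad \int w\,dr=E-1 .$$
The interval of integration has length at least $\epsilon_0$, so $c\le|\log E|\le C$.

**Reduction to Markov operators.** The sets of $s\in[0,1]$ for which $s+n$ is not interior to an avalanche are nonempty, compact and decreasing in $n$. Choose $s_0$ in their intersection, and put $d_n(s)=D(s_0+n+s)$ for $s\in(0,1)$.

Let $\Pi_n$ average over each avalanche of round $n$ and act as the identity elsewhere. It fixes both $d_n$ and $d_{n+1}$. If $K'>0$, dividing (14) by $E$ gives
$$d_n=b\,\Pi_nd_{n+1}+Ud_{n+1}+Vd_n+\text{error},\qquad b=1/E\in[c,1-c].$$
Here $U$ integrates over the labels to the left of the avalanche of $s$ (or of $s$ itself, off avalanches), and $V$ over those to the right. Their kernels lie between $c$ and $C$ on these ranges, and $b+U1+V1=1$.

Since $V$ is a Volterra operator, $(1-V)^{-1}-1$ has a bounded kernel that dominates the kernel of $V$. Hence
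$$d_n=M_nd_{n+1}+r_n,\qquad M_n=(1-V)^{-1}(b\,\Pi_n+U),\qquad \sum_n\|r_n\|_1<\infty .$$
If $K'<0$, the same argument with $b=E$ and kernel $|w|$ gives $d_{n+1}=M_nd_n+r_n$, where $M_n=(1-U)^{-1}(b\,\Pi_n+V)$.

In both cases $M_n$ has two properties.

1. $M_n1=1$, and $M_nf\ge c\int f$ for $f\ge0$. In the first case this follows from $M_nf\ge b\,\Pi_nf+Uf+Vb\,\Pi_nf$, and the second case is symmetric. So $M_n$ contracts oscillation by a factor $1-c$.
2. $M_n=b\,\Pi_n+Q_n$, with $\|b\,\Pi_n\|_{L^1\to L^1}\le1-c$ and $\|Q_n\|_{L^1\to L^\infty}\le C$.

Write $[f]=\|f-\int f\|_1$. Expand a product $M$ of $j$ such operators according to the first factor $Q_n$ that acts. The factors before it contract the $L^1$ norm, and the factors after it contract oscillation. So
$$[Mf]\le C(j+1)(1-c)^j\|f\|_1 .$$
Iterate the recursion, toward $n=\infty$ if $K'>0$ and toward $n=0$ if $K'<0$. Since $d_n$ is bounded, we obtain $\sum_n[d_n]<\infty$. The recursion then also gives $\sum_n|\int d_{n+1}-\int d_n|<\infty$.

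Thus $T(s_0+n+\cdot)$ minus its mean converges in $L^1(0,1)$, and the increments $\int d_n\ge h$ of the means converge. This proves the first assertion.

**Solutions without avalanches.** Here $a(s)=e(s)=s$ and $\kappa=0$. Both $T$ and the stationary function $s/\nu_*$ satisfy (13) exactly. Repeat the argument with $D(s)=T(s)-s/\nu_*$ and $s_0=0$. There are now no errors, and each $d_n$ has oscillation at most $2\Phi$.

If $K'<0$, then $d_{n+1}=M_nd_n$. So $D$ converges exponentially to a constant.

If $K'>0$, then $d_n=M_n\cdots M_{n+j-1}d_{n+j}$ for every $j$. So $D$ is constant, equal to $T(0+)\ge0$. Continuity of $T$ at $1$, together with (9), gives $T(0+)=T(0)\le0$. Hence $T(s)=s/\nu_*$ for $s>0$. Equation (9) then determines $T$ on $(-1,0]$, so the initial law is the stationary one. ∎
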